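\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand\R{{\mathbb{R}}}
\newcommand\N{{\mathbf{N}}}
\newcommand\E{{\mathbf{E}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\X{{\mathbf{X}}}
\newcommand\Y{{\mathbf{Y}}}
\newcommand\eps{{\varepsilon}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}
  \newtheorem{example}[theorem]{Example}
  \newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Infinite sumsets in the almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are infinite sets $B,C$ of natural numbers such that every sum $b+c$ with $b \in B$, $c \in C$ is a prime or a product of two primes. This settles the almost prime form of Erd\H{o}s's question on infinite sumsets in the primes. We also strengthen a theorem of Tao and Ziegler, by finding increasing sequences for which $b_i+c_j$ is prime when $i \leq j$ and has at most three prime factors when $i>j$. The proof builds two interlocking families of finite sets with the Maynard sieve and passes to their ultraproducts. There the sieve bounds produce two kernels whose supports are too large to be disjoint, and the elements of $B$ and $C$ can then be selected one at a time. The question for the primes themselves remains open, and we explain why the method does not reach it.
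\end{abstract}

\maketitle

\section{Introduction}

In \cite{tz}, Tao and Ziegler considered the question, going back to Erd\H{o}s, of whether the primes contain the following pattern.

\begin{definition}[Infinite sumset]
An \emph{infinite sumset} is a set $B+C := \{b+c: b \in B, c \in C\}$, where $B$ and $C$ are both infinite subsets of $\N := \{1,2,\ldots\}$.
\end{definition}

\begin{example}
Every subset of $\N$ of positive upper Banach density contains an infinite sumset. This was proved by Di Nasso, Goldbring, Jin, Leth, Lupini and Mahlburg \cite{dgjllm} when the density exceeds $1/2$, and by Moreira, Richter and Robertson \cite{mrr} in general. The dense theory has since been extended to any number of summands \cite{kmrr} and to all countably infinite abelian groups \cite{ajs}, \cite{li-su}; see \cite{survey} for a survey. None of these results applies to the primes. It follows from work of Granville \cite{granville} that the primes contain an infinite sumset if the prime tuples conjecture is true.
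\end{example}

Maynard's theorem \cite{maynard} shows unconditionally that the primes contain $B+C$ with $C$ infinite and $B$ of any prescribed finite size. The strongest result we know with both sets infinite supplies half of the required sums.

\begin{theorem}[Half of a sumset]\label{half}\cite{tz}
There are natural numbers $b_1<b_2<\ldots$ and $c_1<c_2<\ldots$ such that $b_i+c_j$ is prime whenever $i<j$.
\end{theorem}

\begin{remark}
The other half does not come for free. The set $A := \{4^i+2\cdot 4^j: 1 \leq i<j\}$ contains half of a sumset in this sense. Suppose that it contained an infinite sumset $B+C$, and fix $b<b'$ in $B$. For large $c \in C$ the numbers $b+c$ and $b'+c$ have the same exponent $j$, so $b'-b = 4^{i'}-4^i$. This determines $i$, and hence all large elements of $C$ have the form $2 \cdot 4^j+4^i-b$ with $i$ fixed. Their differences therefore have odd $2$-adic valuation. We have also just seen that differences in $B$ have even valuation, and by symmetry so do differences in $C$, which is absurd.
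\end{remark}

When a problem on primes is out of reach, one usually asks for the same pattern among numbers with boundedly many prime factors, the model being Chen's theorem \cite{chen}. To our knowledge this was open for infinite sumsets, whatever the bound. Sieving a $k$-tuple so that all of its entries are almost prime does not help, as the number of prime factors obtained in that way grows with $k$. Our main result is that two prime factors suffice.

\begin{theorem}[Infinite sumsets in the almost primes]\label{main}
There are infinite sets $B,C \subset \N$ such that, for all $b \in B$ and $c \in C$, the number $b+c$ is either a prime or a product of two primes larger than $(b+c)^{1/4}$.
\end{theorem}

At the price of a third prime factor, we can also complete the pattern in Theorem \ref{half}.

\begin{theorem}[Completing half of a sumset]\label{main-2}
There are natural numbers $b_1<c_1<b_2<c_2<\ldots$ such that $b_i+c_j$ is prime whenever $i \leq j$, and has at most three prime factors, counted with multiplicity, whenever $i>j$.
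\end{theorem}

We do not prove that the primes contain an infinite sumset. The obstruction is discussed in Section \ref{remarks-sec}.

Both theorems are cases of one statement about sets that occupy a large part of a Selberg sieve. Throughout, $x$ is a large real parameter, $o(1)$ refers to the limit $x \to \infty$, and \emph{fixed} means independent of $x$. Implied constants may depend on fixed quantities. The letter $p$ always denotes a prime. For a smooth compactly supported function $F: [0,\infty) \to \R$, let $S(F)$ be the supremum of the support of $F$, and put
$$ \lambda_F(n) := \sum_{d|n} \mu(d) F(\log_x d), \qquad \log_x d := \frac{\log d}{\log x}.$$

\begin{definition}[Sifted weight]\label{weight}
Let $0<\vartheta \leq 1$. A \emph{sifted weight of level $\vartheta$} is a family of functions $a=a_x: \N \to [0,1]$ supported in $(x,2x]$, defined for all large $x$, together with fixed numbers $\eta,M>0$ and a fixed smooth compactly supported function $G: [0,\infty) \to \R$ with $S(G)<\vartheta/2$, such that the following hold.
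\begin{itemize}
\item[(i)] (No small factors) If $a(n) \neq 0$, then every prime factor of $n$ exceeds $x^\eta$.
\item[(ii)] (Majorant) One has $a(n) \leq \lambda_G(n)^2$ for all $n$.
\item[(iii)] (Mass) One has $\sum_n a(n) = (M+o(1)) x/\log x$.
\item[(iv)] (Distribution) For all fixed $\eps,J>0$ one has $\sum_{q \leq x^{\vartheta-\eps}} \Delta(q) \ll x \log^{-J} x$, where
$$ \Delta(q) := \max_{(r,q)=1} \Big| \sum_{n \equiv r \ (q)} a(n) - \frac{1}{\phi(q)} \sum_n a(n) \Big|.$$
\end{itemize}
The \emph{density} of the weight is $\rho := M/\int_0^\infty G'(t)^2\,dt$. Its \emph{support} is the set of $n$ such that $a_x(n)>0$ for some $x$.
\end{definition}

Informally, $\rho$ is the share of the mass of $\lambda_G^2$ that is carried by $a$.

\begin{theorem}[Relative sumset theorem]\label{rel}
Let $a,a'$ be sifted weights with supports $A,A'$ and densities $\rho,\rho'$. If $\rho+\rho'>1$, then there are natural numbers $b_1<c_1<b_2<c_2<\ldots$ such that $b_i+c_j \in A$ for $i \leq j$ and $b_i+c_j \in A'$ for $i>j$.
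\end{theorem}

The weights that we need are supplied by the following proposition, proved in Section \ref{weights-sec}.

\begin{proposition}[Three weights]\label{three}
For every $\eps>0$ there are sifted weights of level $1/2$ of each of the following kinds:
\begin{itemize}
\item[(a)] supported on the primes, with density at least $\frac14-\eps$;
\item[(b)] supported on numbers $n$ with at most two prime factors, all larger than $n^{1/4}$, with density at least $\frac{1+\log 3}{4}-\eps$;
\item[(c)] supported on numbers with at most three prime factors, with density at least $0.77$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main-2}]
Take $\eps := 0.01$. Since $\frac{1+\log 3}{4} = 0.524\ldots$, we may apply Theorem \ref{rel} with $a=a'$ equal to the weight (b), which gives Theorem \ref{main}. Since $0.24+0.77>1$, we may also apply it to the weights (a) and (c), which gives Theorem \ref{main-2}.
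\end{proof}

The difficulty in Theorem \ref{rel} is a circularity. Given a finite set of shifts, the sieve produces integers $n$ for which many of the shifted numbers are almost prime, but one cannot say which. Each new element of $C$ must be such an integer $n$ for the earlier elements of $B$. It must also serve as a successful shift for all later elements of $B$, which have not yet been found.

To deal with this we use Loeb measure, as Bergelson and Tao \cite{bt} do for quasirandom groups. They take an ultraproduct of finite probability spaces, so that an $L^2$ mixing bound with a vanishing error term becomes an exact statement about Loeb measure. They then generate an infinite configuration inside a set of positive measure, by drawing one generator at a time and checking that positive measure survives. In our setting the finite spaces are two sequences of blocks of integers, each block being sampled from a sieve whose shifts are the earlier blocks of the other sequence. A pair correlation bound takes the place of quasirandomness. In the limit it yields a square integrable kernel, which records the intensity with which $b+c$ lies in $A$ when $c$ is much larger than $b$, and which is positive on a set of measure at least about $\rho$. The opposite ordering yields a second kernel, and when $\rho+\rho'>1$ the two supports meet. The sequences are then chosen so as to keep a part of this overlap available at every step.

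Several other ingredients are borrowed. The sieve is Maynard's \cite{maynard}, in the smooth form of \cite{polymath}. The idea of running it on an unbounded number of shifts with unequal success probabilities, and of combining second moment bounds with Bergelson's intersectivity lemma \cite{berg}, is due to Tao and Ziegler \cite{tz}. Bounding pair correlations by placing a Selberg majorant on one shift is a device of Banks, Freiberg and Maynard \cite{bfm}, and sieves of this type were applied to products of two primes in \cite{ggpy}. The threshold $1/2$ for $a=a'$ is a sparse counterpart of the one in \cite{dgjllm}.

\section{Ultraproducts and Loeb measure}

We need only the basic properties of Loeb measure \cite{loeb}, all of which may be found in \cite[\S 2]{bt}. Fix a non-principal ultrafilter $\alpha$ on $\N$, and write $\lim_{s \to \alpha}$ for the limit of a bounded real sequence along $\alpha$. For a finite non-empty set $H$, write $\E_{h \in H} := \frac{1}{|H|} \sum_{h \in H}$.

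Let $X$ be the disjoint union of finite non-empty sets $X_1,X_2,\ldots$, which we call \emph{blocks}. The ultraproduct $\X$ is the set of sequences $(b_s) \in \prod_s X_s$, with two sequences identified if they agree on a set of indices in $\alpha$. Each $P \subset X$ determines the \emph{internal set} $P^* \subset \X$, consisting of the sequences with $\{s: b_s \in P\} \in \alpha$. Removing finitely many elements from $P$ does not change $P^*$. Each bounded function $f: X \to \R$ determines the function $f^*((b_s)) := \lim_{s \to \alpha} f(b_s)$ on $\X$. Note that $(fg)^* = f^*g^*$ and $(1_P)^* = 1_{P^*}$.

\begin{lemma}[Loeb measure]\label{loeb}
There is a probability measure $\nu_X$ on the $\sigma$-algebra generated by the internal subsets of $\X$ such that, for every bounded $f: X \to \R$, the function $f^*$ is measurable and
$$ \int_{\X} f^*\,d\nu_X = \lim_{s \to \alpha} \E_{b \in X_s} f(b).$$
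Every measurable subset of $\X$ agrees with an internal set up to a null set.
\end{lemma}

Given a second such set $Y = \bigcup_t Y_t$, we equip $\X \times \Y$ with the ordinary product measure $\nu := \nu_X \times \nu_Y$. The larger Loeb $\sigma$-algebra of the product, which is essential in \cite{bt}, is not needed here.

\section{An intersectivity theorem}

This section contains the infinitary part of the argument, and involves no number theory. Let $X = \bigcup_s X_s$ and $Y = \bigcup_t Y_t$ be as above.

\begin{definition}[Spread]\label{spread}
Let $\rho>0$. A function $u: X \times Y \to [0,\infty)$ is \emph{$\rho$-spread} if $u(b,\cdot)$ is bounded for each $b \in X$, and there is a sequence $\eps_s \to 0$ with the following property. For each $s$, for all sufficiently large $t$, and for all distinct $b,b' \in X_s$ (or for all $b \in X_s$, where only $b$ appears), one has
\begin{align}
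\E_{c \in Y_t} u(b,c) &\geq 1, \label{s1}\\
\E_{c \in Y_t} u(b,c)u(b',c) &\leq 1/\rho, \label{s2}\\
\E_{c \in Y_t} u(b,c)^2 &\leq \eps_s |X_s|. \label{s3}
\end{align}
For functions on $Y \times X$, the roles of $X$ and $Y$ are exchanged.
\end{definition}

The bound \eqref{s3} allows the support of $u(b,\cdot)$ to become very sparse as $s \to \infty$, and this will happen in our application.

\begin{theorem}[Two-sided intersectivity]\label{inter}
Suppose that $u: X \times Y \to [0,\infty)$ is $\rho$-spread, that $v: Y \times X \to [0,\infty)$ is $\rho'$-spread, and that $\rho+\rho'>1$. Then there are distinct $b_1,b_2,\ldots \in X$ and distinct $c_1,c_2,\ldots \in Y$ such that $u(b_i,c_j)>0$ for $i \leq j$ and $v(c_j,b_i)>0$ for $i>j$.
\end{theorem}

For $b \in X$, write $U_b := u(b,\cdot)^* \in L^\infty(\nu_Y)$. We first show that these sparse functions have a dense limit.

\begin{lemma}[Limiting kernel]\label{kernel}
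If $u$ is $\rho$-spread, then there is a non-negative function $K \in L^2(\nu)$ with $\nu(\{K>0\}) \geq \rho$, such that
\begin{equation}\label{kern}
\int_{P^* \times E} K\,d\nu = \lim_{s \to \alpha} \E_{b \in X_s} 1_P(b) \int_E U_b\,d\nu_Y
\end{equation}
for all $P \subset X$ and all measurable $E \subset \Y$.
\end{lemma}

\begin{proof}
For $P \subset X$ put $T_s(P) := \E_{b \in X_s} 1_P(b) U_b$. Expanding the square, and using Lemma \ref{loeb} with \eqref{s2} off the diagonal and \eqref{s3} on it, we find that
$$ \|T_s(P)\|_{L^2(\nu_Y)}^2 \leq \frac{1}{\rho} \left(\frac{|P \cap X_s|}{|X_s|}\right)^2 + \eps_s.$$
Closed balls in a Hilbert space are weakly compact, so $T_s(P)$ has a weak limit $T(P)$ along $\alpha$. The map $T$ is finitely additive, it takes non-negative values, and
\begin{equation}\label{tb}
\|T(P)\|_{L^2(\nu_Y)} \leq \rho^{-1/2} \nu_X(P^*).
\end{equation}
Also $\int T(X)\,d\nu_Y \geq 1$ by \eqref{s1}.

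Consider the functions $\Theta = \sum_j 1_{P_j^*} \otimes g_j$, where $(P_j)$ is a finite partition of $X$ and $g_j \in L^2(\nu_Y)$. By Lemma \ref{loeb} they form a dense subspace of $L^2(\nu)$. Set $\Lambda(\Theta) := \sum_j \langle T(P_j),g_j \rangle$. This is unchanged when the partition is refined, so it is linear in $\Theta$. By \eqref{tb} and the Cauchy--Schwarz inequality,
$$ |\Lambda(\Theta)| \leq \rho^{-1/2} \sum_j \nu_X(P_j^*) \|g_j\|_{L^2(\nu_Y)} \leq \rho^{-1/2} \|\Theta\|_{L^2(\nu)}.$$
Thus $\Lambda$ is well defined on this subspace, and is represented by some $K$ with $\|K\|_{L^2(\nu)}^2 \leq 1/\rho$. Taking $\Theta = 1_{P^*} \otimes 1_E$ gives \eqref{kern}.

Every measurable subset of $\X \times \Y$ can be approximated in measure by finite disjoint unions of sets $P^* \times E$, so \eqref{kern} allows us to take $K \geq 0$. Finally,
$$ 1 \leq \Big(\int K\,d\nu\Big)^2 \leq \nu(\{K>0\}) \|K\|_{L^2(\nu)}^2 \leq \nu(\{K>0\})/\rho,$$
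as required.
\end{proof}

The next lemma lets us select one element.

\begin{lemma}[Selection]\label{select}
Let $u,K$ be as in Lemma \ref{kernel}, and let $Z$ be a measurable subset of $\{K>0\}$. Suppose that $P \subset X$ and $Q \subset Y$ satisfy $\nu(Z \cap (P^* \times Q^*))>0$. Then there are infinitely many $b \in P$ for which the set $Q_b := \{c \in Q: u(b,c)>0\}$ satisfies $\nu(Z \cap (P^* \times Q_b^*))>0$.
\end{lemma}

\begin{proof}
Let $E$ be the set of $\mathbf{c} \in Q^*$ for which the slice $\{\mathbf{b} \in P^*: (\mathbf{b},\mathbf{c}) \in Z\}$ has positive measure. By Fubini's theorem, $E$ is measurable and $Z \cap (P^* \times E)$ has positive measure. Since $K \geq 0$ everywhere and $K>0$ on $Z$, the left-hand side of \eqref{kern} is positive. Hence for infinitely many $s$ there is $b \in P \cap X_s$ with $\int_E U_b\,d\nu_Y>0$. On $Q^*$ the function $U_b$ vanishes outside $Q_b^*$, so $\nu_Y(E \cap Q_b^*)>0$. The claim follows from the definition of $E$ and Fubini's theorem.
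\end{proof}

\begin{proof}[Proof of Theorem \ref{inter}]
Let $K$ be the kernel of $u$. Let $K'$ be the kernel of $v$, viewed as a function on $\X \times \Y$ by swapping the coordinates. The set $Z := \{K>0\} \cap \{K'>0\}$ has measure at least $\rho+\rho'-1>0$. Call a pair $(P,Q)$ \emph{good} if $\nu(Z \cap (P^* \times Q^*))>0$; thus $(P_0,Q_0) := (X,Y)$ is good.

Suppose that $(P_{i-1},Q_{i-1})$ is good. By Lemma \ref{select} there is $b_i \in P_{i-1}$, different from the earlier choices, such that $(P_{i-1},Q_i)$ is good, where
$$ Q_i := \{c \in Q_{i-1}: u(b_i,c)>0\}.$$
By the same lemma applied to $v$, there is a new element $c_i \in Q_i$ such that $(P_i,Q_i)$ is good, where
$$ P_i := \{b \in P_{i-1}: v(c_i,b)>0\}.$$
This defines the two sequences. If $i \leq j$ then $c_j \in Q_j \subset Q_i$, and if $i>j$ then $b_i \in P_{i-1} \subset P_j$. These are the required properties.
\end{proof}

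\section{Sieve estimates}

We now prepare to construct spread functions. Set
$$ w := \log\log\log x, \qquad W := \prod_{p \leq w} p, \qquad L := \frac{\phi(W)}{W} \log x.$$
Main terms are evaluated by the following result.

\begin{lemma}[Sums of Selberg type]\label{poly}\cite[Lemma 4.1]{polymath}
Let $k \geq 1$ be fixed, and let $F_i,\tilde F_i: [0,\infty) \to \R$ be fixed smooth compactly supported functions for $1 \leq i \leq k$. Then
$$ \sum \prod_{i=1}^k \frac{\mu(d_i)\mu(\tilde d_i) F_i(\log_x d_i) \tilde F_i(\log_x \tilde d_i)}{[d_i,\tilde d_i]} = \Big(\prod_{i=1}^k \int_0^\infty F_i' \tilde F_i' + o(1)\Big) L^{-k},$$
where the sum is over all $d_i,\tilde d_i$ such that $[d_1,\tilde d_1],\ldots,[d_k,\tilde d_k],W$ are pairwise coprime. The same holds with each denominator $[d_i,\tilde d_i]$ replaced by $\phi([d_i,\tilde d_i])$.
\end{lemma}

Fix distinct natural numbers $h_1,\ldots,h_k$ with $k \geq 2$. Let $r$ be a residue class modulo $W$ with $(r+h_i,W)=1$ for all $i$. Write $\sum_n^\flat$ for a sum over $x<n \leq 2x$ with $n \equiv r \ (W)$, and put $\mathcal{N} := x/(WL^k)$. The next lemma is standard, but we include the proof as we need it for general weights.

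\begin{lemma}[Correlations]\label{corr}
Let $F_i,\tilde F_i$ be as in Lemma \ref{poly}.
\begin{itemize}
\item[(i)] If $\sum_i (S(F_i)+S(\tilde F_i))<1$, then
$$ \sum\nolimits_n^\flat \prod_{i} \lambda_{F_i}(n+h_i) \lambda_{\tilde F_i}(n+h_i) = \Big(\prod_{i} \int_0^\infty F_i' \tilde F_i' + o(1)\Big) \mathcal{N}.$$
\item[(ii)] If $a$ is a sifted weight of level $\vartheta$, and $\sum_{i \neq j} (S(F_i)+S(\tilde F_i))<\vartheta$ for some $j$, then
$$ \sum\nolimits_n^\flat a(n+h_j) \prod_{i \neq j} \lambda_{F_i}(n+h_i) \lambda_{\tilde F_i}(n+h_i) = \Big(M \prod_{i \neq j} \int_0^\infty F_i' \tilde F_i' + o(1)\Big) \mathcal{N}.$$
\end{itemize}
\end{lemma}

\begin{proof}
For large $x$, every prime dividing some $h_i-h_{i'}$ with $i \neq i'$ divides $W$. Expand the divisor sums. The conditions $n \equiv r \ (W)$ and $[d_i,\tilde d_i] \mid n+h_i$ are then inconsistent unless $W$ and the $[d_i,\tilde d_i]$ are pairwise coprime. When they are coprime, the conditions define one residue class modulo $q := W \prod_i [d_i,\tilde d_i]$.

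In case (i), this class contains $x/q+O(1)$ elements of $(x,2x]$. There are $O(x^{1-\eps})$ non-zero terms for some fixed $\eps>0$, and the claim follows from Lemma \ref{poly}.

In case (ii), the products run over $i \neq j$, and the non-zero terms have $q$ squarefree with $q \leq x^{\vartheta-\eps}$ for some fixed $\eps>0$. The class of $n+h_j$ modulo $q$ is primitive, because it is $r+h_j$ modulo $W$ and $h_j-h_i$ modulo $[d_i,\tilde d_i]$. The sum of $a(n+h_j)$ over the relevant $n \in (x,2x]$ is therefore
$$ \frac{1}{\phi(q)} \sum_m a(m) + O(\Delta(q)+1).$$
By Definition \ref{weight}(iii) and Lemma \ref{poly}, the first term gives the stated main term, since $\phi(W) \log x = WL$.

Each $q$ arises from at most $(3k)^{\omega(q)}$ tuples, where $\omega(q)$ is the number of prime factors of $q$. The terms $O(1)$ thus contribute $O(x^{1-\eps/2})$. Using the trivial bound $\Delta(q) \ll x/\phi(q)$, the remaining error is
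$$ \ll \Big(x \sum_{q \leq x} \frac{\mu(q)^2 (9k^2)^{\omega(q)}}{\phi(q)}\Big)^{1/2} \Big(\sum_{q \leq x^{\vartheta-\eps}} \Delta(q)\Big)^{1/2}.$$
The first sum is $O(\log^{O(1)} x)$, so by Definition \ref{weight}(iv) this is $O(x \log^{-J} x)$ for every fixed $J$. As $\mathcal{N} \geq x \log^{-k-1} x$ for large $x$, both errors are acceptable.
\end{proof}

We need a version of the Maynard sieve in which the success probability of a shift is essentially unaffected when further shifts are added. Fix a smooth function $\psi \geq 0$ supported in $(1/2,1)$ with $\int \psi^2=1$, and let $\kappa := \int \psi>0$. A \emph{scale} is a number $\ell \in \{1/2,1/4,1/8,\ldots\}$. For a scale $\ell$, define
$$ \Psi_\ell(t) := \ell^{-1/2} \int_t^\infty \psi(y/\ell)\,dy \qquad (t \geq 0).$$
Then
\begin{equation}\label{psi}
S(\Psi_\ell) \leq \ell, \qquad \Psi_\ell(0) = \kappa \sqrt{\ell}, \qquad \int_0^\infty \Psi_\ell' \Psi_{\tilde \ell}' = 1_{\ell = \tilde \ell}.
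\end{equation}

\begin{definition}[Profile]
Let $\tau>0$. A \emph{$\tau$-profile} is a finitely supported probability distribution $\pi$ on the scales $\ell \leq \tau$. Its \emph{cost} and \emph{yield} are
$$ \sigma(\pi) := \sum_\ell \pi(\ell) \ell, \qquad \theta(\pi) := \Big(\kappa \sum_\ell \sqrt{\pi(\ell) \ell}\Big)^2.$$
\end{definition}

The gain in Maynard's method corresponds to the fact that the yield can be much larger than the cost.

\begin{lemma}[Efficient profiles]\label{eff}
For any $\tau,\eps,R>0$ there are a $\tau$-profile $\pi$ and an integer $N \geq R$ such that $N\sigma(\pi) \leq \eps$ and $N\theta(\pi) \geq R$.
\end{lemma}

\begin{proof}
Take $D$ distinct scales $\ell \leq \tau$, and put $\pi(\ell) := \gamma/\ell$ on these, where $\gamma$ normalises the sum to be $1$. Then $\gamma \leq 2^{-D}$, $\sigma(\pi) = \gamma D$ and $\theta(\pi) = \kappa^2 \gamma D^2$. Let $N := \lfloor \eps/(\gamma D) \rfloor$. As $D \to \infty$ we have $N \to \infty$, and eventually $N\theta(\pi) \geq \eps \kappa^2 D/2$.
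\end{proof}

\begin{proposition}[Sieve distribution]\label{host}
Let $a$ be a sifted weight of level $\vartheta$ and density $\rho$, with data $\eta,M,G$. Let $0<\delta \leq 1/4$, and let $0<\tau \leq \eta$ satisfy $4\tau+2S(G)<\vartheta$. Let $h_1,\ldots,h_k$ be distinct natural numbers with $k \geq 2$, and let $\pi_1,\ldots,\pi_k$ be $\tau$-profiles with $\sum_i \sigma(\pi_i) \leq \delta\tau$. Let $w_0 \geq k$, and for each $p \leq w_0$ let $r_p$ be a residue with $r_p+h_i \not\equiv 0 \ (p)$ for all $i$.

Then for every sufficiently large $x$ there is a random integer $n \in (x,2x]$, always satisfying $n \equiv r_p \ (p)$ for $p \leq w_0$, such that the random variables
$$ u_j := \frac{a(n+h_j)}{M \theta(\pi_j)}$$
obey the bounds
$$ 1-2\delta \leq \E u_j \leq 2, \qquad \E u_j u_{j'} \leq \frac{1}{(1-2\delta)\rho} \quad (j \neq j').$$
\end{proposition}

\begin{proof}
For $w_0<p \leq w$ we have $p>k$, so there is a residue $r_p$ with $r_p+h_i \not\equiv 0 \ (p)$ for all $i$. Let $r$ be the class modulo $W$ determined by all the $r_p$. Write $\theta_j := \theta(\pi_j)$, and define
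$$ \Phi(n) := \sum_{\ell_1+\ldots+\ell_k \leq 2\tau} \ \prod_{i=1}^k \sqrt{\pi_i(\ell_i)}\, \lambda_{\Psi_{\ell_i}}(n+h_i).$$
This is a finite sum over tuples of scales. We draw $n$ from the range of $\sum_n^\flat$ with probability proportional to $\Phi(n)^2$.

It is convenient to regard $\ell_1,\ldots,\ell_k$ as independent random scales with laws $\pi_1,\ldots,\pi_k$. By Markov's inequality,
\begin{equation}\label{markov}
\P(\ell_1+\ldots+\ell_k \leq \tau) \geq 1-\delta.
\end{equation}
Expand $\Phi^2$ and apply Lemma \ref{corr}(i), as we may since $4\tau<1$. By \eqref{psi} only the diagonal terms contribute to the main term, and so
\begin{equation}\label{mass}
\sum\nolimits_n^\flat \Phi(n)^2 = (I+o(1)) \mathcal{N}, \qquad I := \P(\ell_1+\ldots+\ell_k \leq 2\tau) \in [1-\delta,1].
\end{equation}

Next, suppose that $a(n+h_j) \neq 0$. Every divisor of $n+h_j$ other than $1$ then exceeds $x^\eta \geq x^\tau$, so $\lambda_{\Psi_\ell}(n+h_j) = \kappa\sqrt{\ell}$ for all $\ell \leq \tau$. Hence
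$$ \Phi(n) = \sum_{(\ell_i)_{i \neq j}} \beta_j((\ell_i)_{i \neq j}) \prod_{i \neq j} \sqrt{\pi_i(\ell_i)}\, \lambda_{\Psi_{\ell_i}}(n+h_i),$$
where
$$ \beta_j((\ell_i)_{i \neq j}) := \kappa \sum_{\ell_j:\ \ell_1+\ldots+\ell_k \leq 2\tau} \sqrt{\pi_j(\ell_j) \ell_j}.$$
We always have $0 \leq \beta_j \leq \sqrt{\theta_j}$. Moreover $\beta_j = \sqrt{\theta_j}$ when $\sum_{i \neq j} \ell_i \leq \tau$, and $\beta_j=0$ when $\sum_{i \neq j} \ell_i>2\tau$. Lemma \ref{corr}(ii), \eqref{psi} and \eqref{markov} now give
\begin{equation}\label{first}
\sum\nolimits_n^\flat a(n+h_j) \Phi(n)^2 = (M\, \E \beta_j^2+o(1)) \mathcal{N}, \qquad (1-\delta)\theta_j \leq \E \beta_j^2 \leq \theta_j.
\end{equation}

Finally, suppose that $a(n+h_j)a(n+h_{j'}) \neq 0$ with $j \neq j'$. In the same way, $\Phi(n)$ is equal to
$$ \Phi_{jj'}(n) := \sum_{(\ell_i)_{i \neq j,j'}} \beta_{jj'}((\ell_i)_{i \neq j,j'}) \prod_{i \neq j,j'} \sqrt{\pi_i(\ell_i)}\, \lambda_{\Psi_{\ell_i}}(n+h_i),$$
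where the fixed coefficients satisfy $0 \leq \beta_{jj'} \leq \sqrt{\theta_j \theta_{j'}}$ and vanish when $\sum_{i \neq j,j'} \ell_i>2\tau$. By Definition \ref{weight}(ii), for every $n$ we have
$$ a(n+h_j) a(n+h_{j'}) \Phi(n)^2 \leq a(n+h_j) \lambda_G(n+h_{j'})^2 \Phi_{jj'}(n)^2.$$
As $2S(G)+4\tau<\vartheta$, Lemma \ref{corr}(ii) applies to the right-hand side, with $F_{j'} = \tilde F_{j'} = G$. Since $\int_0^\infty G'(t)^2\,dt = M/\rho$, we obtain
\begin{equation}\label{second}
\sum\nolimits_n^\flat a(n+h_j) a(n+h_{j'}) \Phi(n)^2 \leq \Big(\frac{M^2 \theta_j \theta_{j'}}{\rho}+o(1)\Big) \mathcal{N}.
\end{equation}
Dividing \eqref{first} and \eqref{second} by \eqref{mass} gives the claims for large $x$.
\end{proof}

\section{Proof of Theorem \ref{rel}}

Let $a,a'$ be as in the theorem. For $0<\delta \leq 1/4$ put
$$ \rho_\delta := (1-3\delta)^2 \Big(\frac{1}{(1-2\delta)\rho}+\delta\Big)^{-1},$$
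and define $\rho'_\delta$ similarly. Fix $\delta$ so small that $\rho_\delta+\rho'_\delta>1$. Fix $\tau>0$ so small that it satisfies the hypotheses of Proposition \ref{host} for both weights.

We will construct finite sets $H_1,H_2,\ldots \subset \N$, each lying entirely to the right of its predecessors, together with $\tau$-profiles $\pi_1,\pi_2,\ldots$. Writing $N_t := |H_t|$ and $\theta_t := \theta(\pi_t)$, we require that
\begin{equation}\label{budget}
N_t \geq t+1, \qquad N_t \sigma(\pi_t) \leq 2^{-t} \delta\tau, \qquad N_t \theta_t \geq t.
\end{equation}
The blocks of odd index will contain the $b_i$, and those of even index will contain the $c_j$. To avoid congruence obstructions, we maintain the following property of the blocks constructed so far.
\begin{itemize}
\item[($*$)] For every prime $p$ there are residues $\xi_p,\zeta_p$ modulo $p$ such that $\xi_p+\zeta_p \not\equiv 0$, $\xi_p+c \not\equiv 0$ for all $c$ in even blocks, and $\zeta_p+b \not\equiv 0$ for all $b$ in odd blocks.
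\end{itemize}
Before any block is constructed this holds with $\xi_p=0$ and $\zeta_p=1$.

Observe that ($*$) survives the addition of $H_t$ provided that, for all primes
$$ p \leq w_t := N_1+\ldots+N_t+2,$$
every element of $H_t$ is congruent to $\xi_p$ (if $t$ is odd) or to $\zeta_p$ (if $t$ is even). Indeed, for these primes we keep $\xi_p$ and $\zeta_p$. For $p>w_t$ we choose first $\xi_p$ and then $\zeta_p$ afresh, which is possible since each has to avoid fewer than $p$ classes.

To begin, use Lemma \ref{eff} to choose $\pi_1,N_1$ obeying \eqref{budget}. Let $H_1$ consist of $N_1$ natural numbers satisfying the congruences just described.

Now suppose that $t$ is even and that the earlier blocks have been constructed. Let $h_1,\ldots,h_k$ be the elements of the earlier odd blocks, and assign to each the profile of its block. By \eqref{budget} we have $k \geq 2$, and the total cost is at most $\delta\tau$. Let $\Gamma \geq 1$ be an upper bound for the numbers $1/(M\theta_s)$ with $s<t$. By Lemma \ref{eff}, choose $\pi_t,N_t$ obeying \eqref{budget} and also
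\begin{equation}\label{nt}
N_t > (k+k^2) \Gamma^4 \delta^{-2}.
\end{equation}

We apply Proposition \ref{host} to the weight $a$, with $w_0 := w_t$ and $r_p := \zeta_p$. Do so for $N_t$ sufficiently large values $x_1,\ldots,x_{N_t}$ of $x$, where $x_1$ exceeds all elements of earlier blocks and $x_{i+1}>2x_i$. Let $n_1,\ldots,n_{N_t}$ be the resulting random integers, drawn independently. They are automatically distinct. For $b$ in an earlier odd block $H_s$, set
$$ u(b,n_i) := \frac{a_{x_i}(b+n_i)}{M\theta_s} \in [0,\Gamma].$$
Consider the $k+k^2$ averages over $i$ of the quantities $u(b,n_i)$ and $u(b,n_i)u(b',n_i)$, where $b=b'$ is allowed. Each has variance at most $\Gamma^4/N_t$. By Chebyshev's inequality and \eqref{nt}, there is an outcome in which all of them are within $\delta$ of their expectations. Fix such an outcome and put $H_t := \{n_1,\ldots,n_{N_t}\}$. Then ($*$) is preserved. For odd $s<t$ and distinct $b,b' \in H_s$, Proposition \ref{host} gives
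\begin{align}
\E_{c \in H_t} u(b,c) &\geq 1-3\delta, \label{e1}\\
\E_{c \in H_t} u(b,c)u(b',c) &\leq \frac{1}{(1-2\delta)\rho}+\delta, \label{e2}\\
\E_{c \in H_t} u(b,c)^2 &\leq \frac{2}{M\theta_s}+\delta, \label{e3}
\end{align}
where in \eqref{e3} we used the bound $u(b,c) \leq 1/(M\theta_s)$.

For odd $t>1$ we proceed in the same way with the parities exchanged, using the weight $a'$ and the residues $\xi_p$. This produces $H_t$ and numbers $v(c,b)$, for $b \in H_t$ and $c$ in an earlier even block, which obey the analogues of \eqref{e1}--\eqref{e3}.

Now put $X_s := H_{2s-1}$ and $Y_s := H_{2s}$. Extend $u$ to $X \times Y$, and $v$ to $Y \times X$, by zero. For $b \in H_s$, the function $u(b,\cdot)$ is bounded by $1/(M\theta_s)$. By \eqref{budget}, the right-hand side of \eqref{e3} divided by $N_s$ tends to zero as $s \to \infty$. Together with \eqref{e1} and \eqref{e2}, this shows that $u/(1-3\delta)$ is $\rho_\delta$-spread. Similarly, $v/(1-3\delta)$ is $\rho'_\delta$-spread.

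Theorem \ref{inter} therefore provides sequences with $u(b_i,c_j)>0$ for $i \leq j$ and $v(c_j,b_i)>0$ for $i>j$. By construction, $u(b,c)>0$ implies that $b<c$ and $b+c \in A$, while $v(c,b)>0$ implies that $c<b$ and $b+c \in A'$. This proves Theorem \ref{rel}. $\Box$

\section{Proof of Proposition \ref{three}}\label{weights-sec}

We use the Bombieri--Vinogradov theorem in the form due to Pan, Ding and Wang \cite{pdw}; see also \cite[Chapter 8]{pan}. Let $\Pi(y)$ be the number of primes up to $y$, and let $\Pi(y;m,q,r)$ be the number of primes $p$ with $mp \leq y$ and $mp \equiv r \ (q)$.

\begin{theorem}[Mean value theorem]\label{pdw}
Let $\eps,J>0$ be fixed. Uniformly over all functions $f: \N \to [-1,1]$, one has
$$ \sum_{q \leq x^{1/2-\eps}} \max_{x \leq y \leq 2x} \max_{(r,q)=1} \bigg| \sum_{\substack{m \leq x^{1-\eps} \\ (m,q)=1}} f(m) \Big(\Pi(y;m,q,r)-\frac{\Pi(y/m)}{\phi(q)}\Big) \bigg| \ll \frac{x}{\log^J x}.$$
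\end{theorem}

Let $0<\eta<1/4$. Let $G: [0,\infty) \to [0,1]$ be smooth, with $G(0)=1$ and $S(G)<1/4$. We can choose $G$ so that it is as close as we wish to $\max(1-4t,0)$ in the uniform norm, and so that $\int_0^\infty G'(t)^2\,dt$ is as close as we wish to $4$. All three weights will have the form
$$ a(n) := 1_{(x,2x]}(n) \sum_{mp=n} f(m).$$
Write $z := (2x)^{1/4}$, and define $f$ as follows, with $f(m) := 0$ in all cases not listed.
\begin{itemize}
\item[(a)] Put $f(1) := 1$.
\item[(b)] In addition to (a), put $f(p_2) := 1$ for $z<p_2 \leq x^{1/2}$.
\item[(c)] In addition to (b), put $f(p_1) = f(p_1p_2) := (1-G(\log_x p_1))^2$ for $x^\eta<p_1 \leq x^{1/4}$ and $z<p_2 \leq (x/p_1)^{1/2}$.
\end{itemize}
In each case $f$ is supported on $m \leq x^{5/8}$. Suppose that $n=mp \in (x,2x]$ and $f(m) \neq 0$. Then $p>x/m$, so $p$ exceeds every prime factor of $m$, and also exceeds $z$ when $x$ is large. The representation is therefore unique, so $0 \leq a \leq 1$. The supports are as claimed, and Definition \ref{weight}(i) holds. Divisors larger than $x^{1/4}$ contribute nothing to $\lambda_G(n)$. Hence $\lambda_G(n) = 1-G(\log_x p_1)$ if $m$ has a factor $p_1$ as in (c), and $\lambda_G(n)=1$ otherwise. This gives Definition \ref{weight}(ii).

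We next check Definition \ref{weight}(iv) with $\vartheta=1/2$, where we may assume $\eps<3/8$. We have
\begin{equation}\label{total}
\sum_n a(n) = \sum_m f(m) (\Pi(2x/m)-\Pi(x/m)).
\end{equation}
Theorem \ref{pdw}, with $y=x$ and $y=2x$, gives the required bound, except that \eqref{total} is replaced by the same sum restricted to $(m,q)=1$. All prime factors of the relevant $m$ exceed $x^\eta$, and a modulus $q \leq x$ has at most $1/\eta$ such prime factors. The restriction thus changes \eqref{total} by $O(x^{1-\eta}\log x)$. This remains negligible after dividing by $\phi(q)$ and summing over $q$.

It remains to compute $M$. Since $x/m \geq x^{3/8}$, the prime number theorem shows that \eqref{total} equals
$$ (1+o(1)) \frac{x}{\log x} \sum_m \frac{f(m)}{m(1-\log_x m)}.$$
We evaluate the sum by Mertens' theorem and partial summation. In case (a), $M=1$. In case (b),
$$ M = 1+\int_{1/4}^{1/2} \frac{dt}{t(1-t)} = 1+\log 3.$$
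Dividing by $\int_0^\infty G'(t)^2\,dt$ proves (a) and (b). In case (c), the identity
$$ \int_{1/4}^{(1-t)/2} \frac{dy}{y(1-t-y)} = \frac{\log(3-4t)}{1-t}$$
gives
$$ M = 1+\log 3+\int_\eta^{1/4} (1-G(t))^2\, \frac{1+\log(3-4t)}{t(1-t)}\,dt.$$
As $G$ approaches $\max(1-4t,0)$ and then $\eta \to 0$, the integral approaches
$$ \int_0^{1/4} \frac{16t\,(1+\log(3-4t))}{1-t}\,dt \geq 16(1+\log 2)\Big(\log\frac43-\frac14\Big) > 1.02.$$
We can therefore arrange that $M>3.11$. Since $3.11/4>0.77$, claim (c) follows. $\Box$

\section{Remarks on the primes}\label{remarks-sec}

The primes have density at most $1/4$ in the weights constructed above, while Theorem \ref{rel} with $a=a'$ requires more than $1/2$. Even the Elliott--Halberstam conjecture, which gives the primes level $1$, only yields densities arbitrarily close to $1/2$ from below. The missing factor is the one familiar from the parity problem. It cannot be recovered by improving the infinitary argument alone.

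\begin{example}[The threshold is sharp]
Let the blocks $X_s,Y_s$ have $2s$ elements each. Colour half of each block red and the other half blue. Let $u(b,c) := 2$ if $b,c$ have the same colour, let $v(c,b) := 2$ if they have different colours, and let both functions vanish otherwise. Then $u$ and $v$ are $\frac12$-spread. However, the positivity of $u(b_1,c_1)$, $u(b_1,c_2)$ and $u(b_2,c_2)$ forces $b_2$ and $c_1$ to have the same colour, so that $v(c_1,b_2)=0$. Thus Theorem \ref{inter} fails when $\rho=\rho'=1/2$.
\end{example}

At level $1$, on the other hand, a thin set of products of two primes is already enough. The hypothesis below is of generalised Elliott--Halberstam type and is unproved. It is not used elsewhere in the paper.

\begin{proposition}[Nearly equal factors]
Let $0<\eps<1/4$. Let $a$ be the indicator function of the $n \in (x,2x]$ that are either prime or of the form $p_1p_2$ with $x^{1/2-\eps}<p_1 \leq x^{1/2}$. If $a$ obeys Definition \ref{weight}(iv) with $\vartheta=1$, then the support of $a$ contains an infinite sumset.
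\end{proposition}

\begin{proof}
Take $G$ with $G(0)=1$, $S(G)<\frac12-\eps$, and $\int_0^\infty G'(t)^2\,dt$ close to $2/(1-2\eps)$. Then $\lambda_G(n)=1$ whenever $a(n) \neq 0$. As in Section \ref{weights-sec},
$$ M = 1+\log\frac{1+2\eps}{1-2\eps} \geq 1+4\eps.$$
Since $(1+4\eps)(1-2\eps)>1$, the density can be made larger than $1/2$, and Theorem \ref{rel} applies.
\end{proof}

Finally, Lemma \ref{select} gives no control on the block from which the next element is drawn. Our proof therefore provides no explicit bound on the growth of $B$ and $C$.

\end{document}
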